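\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\epsilon}
\def\cL{\mathcal{L}}
\def\cJ{\mathcal{J}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\fe{\mathfrak{e}}
\def\fn{\mathfrak{n}}
\def\sK{\mathsf{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Core instability and meandering of spiral waves]{On the core instability and meandering of spiral waves in the complex Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the one-armed spiral wave of the planar complex Ginzburg--Landau equation with dispersion coefficients $b>c\gg1$. We prove that it is spectrally stable up to a threshold $b\sim\frac83c^3$ and nonlinearly unstable beyond it. At the threshold a simple pair of exponentially small eigenvalues crosses the imaginary axis, and a branch of meandering Archimedean spirals bifurcates. We also prove that straight scroll waves in $\R^3$ are already linearly unstable for $b\ge2c^2$.
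\end{abstract}
\maketitle

\section{Introduction}
Spiral waves are the typical patterns of two-dimensional oscillatory media. Near a supercritical Hopf bifurcation these media are described by the complex Ginzburg--Landau equation
\begin{equation}\label{cgl}
\partial_tA=A+(1+ib)\Delta A-(1+ic)|A|^2A,\qquad x\in\R^2,
\end{equation}
see \cite{AK}. For $b=0$ this is the standard example of a $\lambda$--$\omega$ system. Up to scaling, the profile of a spiral wave of \eqref{cgl} depends only on the \emph{twist}
$$
q=\frac{b-c}{1+bc}.
$$
Kopell and Howard \cite{KH} constructed spiral waves for small twist, and Hagan \cite{Ha} found formally that their asymptotic wavenumber is exponentially small in $q$. Aguareles, Baldom\`a and M-Seara showed in \cite{ABS1} that the expansion of the wavenumber in powers of $q$ vanishes to all orders. In \cite{ABS2} they proved the exponential asymptotics.

These results identify the spiral, but they do not say when it can be observed. Stability depends on $b$ as well as on $q$. Aranson, Kramer and Weber \cite{AKW} discovered numerically that for large $b$ the core of the spiral accelerates spontaneously. They related this \emph{core instability} to the Galilean invariance of the limit $b=\infty$. Aranson and Bishop \cite{AB} found that the same mechanism makes vortex lines stretch in three dimensions, although the line tension is positive \cite{GOG}. In \cite{ABK} the friction coefficient of the core was computed formally for large $c$, and its real part was found to be negative.

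A loss of stability through a complex pair of core eigenvalues is expected to produce \emph{meandering} spirals, whose tip moves with a second frequency \cite{Ba}. The centre manifold theory of this transition \cite{SSW} needs a spectral gap, and Archimedean spirals have none. Sandstede and Scheel \cite{SS1,SS2} developed the linear theory of Archimedean spirals, with hypotheses on the point spectrum; see also the discussion in \cite{LS}. We know of no published proof of the core instability of \eqref{cgl}, or of the existence of meandering spirals for this equation on the plane.

In this paper we determine the spectrum of the one-armed spiral in the closed right half-plane, away from the origin, for all $b>c$ when $c$ is large. Stability is lost on a curve
\begin{equation}\label{law}
b=\tfrac83\,c^3\,(1+o(1)),\qquad c\to\infty,
\end{equation}
and meandering spirals bifurcate at every point of this curve. We have not found \eqref{law} in the literature, even as a formal prediction. On this curve the twist tends to zero and the emitted plane waves are stable. The growth rate is proportional to the square of the wavenumber, so the instability lies beyond all orders of the expansion in \cite{ABS1}.

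The main step is an explicit dispersion relation for the motion of the core. Its derivation uses Hagan's Cole--Hopf description of the far field and the Galilean mode of \cite{AKW}. The friction coefficient is the first Taylor coefficient of a root of this relation. The threshold comes from the balance between the first two coefficients.

Section \ref{sec:main} contains the statements and some estimates for the profile. In Section \ref{sec:spec} we derive the dispersion relation and locate the spectrum. In Section \ref{sec:bif} we construct the meandering spirals and treat scroll waves.

\section{Main result: the stability threshold}\label{sec:main}
Let $b>c>0$ and $\e=1/b$. Given $k\in(0,1)$, put $d^2=(1-k^2)(1+bc)/(1+b^2)$, $\kappa=k/d$ and
$$
A(t,x)=\sqrt{1-k^2}\;e^{-i(c+(b-c)k^2)t}\;U\big(d^2(1+b^2)t/b,\;d\,x\big).
$$
Each $\kappa>0$ corresponds to exactly one $k$, and \eqref{cgl} becomes
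\begin{equation}\label{eqU}
(\e-i)\,\partial_tU=\Delta U+\kappa^2U+(1-iq)(1-|U|^2)U.
\end{equation}
In polar coordinates $(r,\vartheta)$, the spiral is an equilibrium $U_0=f(r)e^{i\chi}$ with $\chi=\vartheta+\int_0^rv$. Writing $p=f'/f$ and $g=1-f^2$, its profile satisfies
\begin{equation}\label{prof}
f''+\frac{f'}r=\Big(\frac1{r^2}+v^2-\kappa^2-g\Big)f,\qquad
v'+\Big(\frac1r+2p\Big)v=qg .
\end{equation}
We use the following part of \cite[Theorem 2.5]{ABS2}, rescaled so that $f(\infty)=1$.

\begin{theorem}[\cite{ABS2}]\label{known}
For every small $q>0$ there is $\kappa>0$ such that \eqref{prof} has a solution with $f(0)=v(0)=0$, with $f$ positive and increasing for $r>0$, and with $f\to1$, $v\to\kappa$ as $r\to\infty$. The number
$$
\alpha:=q\kappa
$$
satisfies $C^{-1}\le\alpha\,e^{\pi/(2q)}\le C$.
\end{theorem}

From now on $U_0$ is this solution. The linearization of \eqref{eqU} at $U_0$ is
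$$
Lu=(\e-i)^{-1}\Big[\Delta u+\kappa^2u+(1-iq)\big((1-2f^2)u-U_0^2\,\bar u\big)\Big].
$$
It is a real-linear operator on $L^2(\R^2;\C)$ with domain $H^2$, and its spectrum is that of its complexification. Concretely, we write $u=U_0(y+i\phi)$ with $y,\phi$ real, and then allow $y,\phi$ to be complex. The operator preserves each \emph{mode} $m\in\mathbb Z$, which consists of the pairs $(y(r),\phi(r))e^{im\vartheta}$. Complex conjugation exchanges $(\lambda,m)$ and $(\bar\lambda,-m)$. Let
$$
\Sigma=\{\lambda\in\operatorname{spec}L:\ \re\lambda\ge0,\ \lambda\ne0\}.
$$

\begin{theorem}\label{main}
There are $\e_0,q_0>0$ and a function
$$
\e_*(q)=\tfrac38\,q^3\,(1+o(1)),\qquad q\to0,
$$
such that the following holds for $0<q\le q_0$ and $0<\e\le\e_0$.
\begin{enumerate}[(i)]
\item For $\e\le q^3$ the operator $L$ has an eigenvalue $\lambda_1(\e)$ in mode $1$. It is analytic in $\e$ and, uniformly in $\e$ as $q\to0$,
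\begin{equation}\label{lam1}
\lambda_1=\e\,\kappa^2\Big(\frac{4i}q+2-\frac{16\,\e}{3q^3}+o(1)\Big).
\end{equation}
Its real part has the sign of $\e_*-\e$, and $\re\lambda_1'(\e_*)<0$.
\item If $\e>\e_*$, then $\Sigma$ is empty.
\item If $\e\le\e_*$, then $\Sigma=\{\lambda_1,\bar\lambda_1\}$, and both eigenvalues are algebraically simple.
\item If $\e<\e_*$, the spiral is nonlinearly unstable modulo symmetries. There is $\eta_0>0$ such that some solutions of \eqref{eqU} with $U(0)-U_0$ arbitrarily small in $H^2$ reach $L^\infty$-distance $\eta_0$ from the set $\{e^{is}U_0(\cdot-x_0):s\in\R,\ x_0\in\R^2\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $b>c$, then $\e$ and $q$ are both less than $1/c$, so Theorem \ref{main} covers every $b>c$ once $c$ is large. Moreover $\e/q^3>c^3/b$, and $qc\to1$ when $b/c\to\infty$ and $c\to\infty$. Hence, for any $\eta>0$ and $c\ge c_0(\eta)$, the spiral is spectrally stable if $c<b\le(\frac83-\eta)c^3$ and unstable if $b\ge(\frac83+\eta)c^3$.
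\end{remark}

By \eqref{lam1}, $\lambda_1(\e_*)=i\Omega_*$ with $\Omega_*=\frac32\alpha^2(1+o(1))$. This is the frequency of the meander.

\begin{theorem}\label{meander}
For each $q\in(0,q_0]$ there are analytic real functions $\e(s)$, $\Omega(s)$, $\varpi(s)$ of a small parameter $s$, equal to $\e_*,\Omega_*,0$ at $s=0$, and smooth bounded functions $U_s$ on $\R^2$, such that
\begin{equation}\label{mrw}
U(t,r,\vartheta)=e^{i(\varpi-\Omega)t}\,U_s(r,\vartheta+\Omega t)
\end{equation}
solves \eqref{eqU} with $\e=\e(s)$. As $s\to0$, $U_s\to U_0$ locally uniformly. Moreover:
\begin{enumerate}[(i)]
\item $U_s$ has exactly one zero, at a distance comparable to $|s|$ from the origin. For $s\neq0$ the tip of the spiral therefore travels around a circle.
\item $U_s=F_s(r)e^{i\vartheta}+o(1)$ as $r\to\infty$, where $|F_s|$ and $(\arg F_s)'$ have positive limits.
\end{enumerate}
\end{theorem}

The function $U_0$ is also an equilibrium of \eqref{eqU} on $\R^3$, the straight scroll wave. It is unstable in a much larger region, which contains $b\ge2c^2$ for large $c$.

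\begin{theorem}\label{scroll}
If $q$ is small and $0<\e\le\frac34q^2$, the complexified linearization of \eqref{eqU} on $\R^3$ at $U_0$ has a solution $e^{\lambda t+i\xi x_3}u(x_1,x_2)$ with $\xi>0$, $0\ne u\in H^2(\R^2)$ and $\re\lambda>0$.
\end{theorem}

\begin{remark}
For $\e>\e_*$ we prove only spectral stability. We do not determine the direction of the branch in Theorem \ref{meander} or the stability of its solutions, and we do not claim that the range in Theorem \ref{scroll} is optimal.
\end{remark}

Constants $C$ do not depend on the small parameters. We write $O(\rho^{a+})$ for a quantity bounded by $C\rho^{a+\eta}$, where $\eta>0$ may be fixed as small as we wish. The constant $C$ and the required smallness of the parameters may depend on $\eta$. The exponent $a-$ has the analogous meaning.

\subsection{Estimates for the profile}
We introduce
$$
V=rv,\qquad h=\exp\Big(-q\int_0^rv\Big),\qquad Z=h\,(V+i),
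$$
and $\fe=g-(v^2+r^{-2}-\kappa^2)-2pv/q$. By \eqref{prof},
\begin{equation}\label{eqZ}
rV'=q\big(1+V^2+r^2(\fe-\kappa^2)\big),\qquad rZ'=-iqZ+qr^2h\,(\fe-\kappa^2).
\end{equation}
Let $f_0e^{i\vartheta}$ be the Ginzburg--Landau vortex. Thus $f_0$ is the unique solution of \eqref{prof} with $q=\kappa=v=0$, $f_0(0)=0$ and $f_0(\infty)=1$, see \cite{HH}.

\begin{lemma}\label{lem:prof}
As $q\to0$, $U_0\to f_0e^{i\vartheta}$ in $C^\infty_{\rm loc}$ and $f\to f_0$ uniformly. We have $0<v\le qr/2$, and $v\ge\kappa/2$ for $r\ge2/\kappa$. With $\rho=r/(1+\alpha r)$ and $r\ge1$,
\begin{equation}\label{est}
v=O(q\rho^{-1+}),\quad g=O(\rho^{-2+}),\quad p=O(\rho^{-3+}),\quad |p'|+|\fe|=O(\rho^{-4+}).
\end{equation}
On $[1,1/\alpha]$ we have $C^{-1}\le|Z|\le C$ and $h\ge q/C$, and
\begin{equation}\label{res}
\int_1^{1/\alpha}\frac{dr}{rh^2}\le\frac C{q^2}.
\end{equation}
\end{lemma}

\begin{proof}
From $rf^2v=q\int_0^rtf^2g\,dt$ and the monotonicity of $f$ we get $0<v\le qr/2$, and then $v'\le q$. By elliptic regularity, $U_0$ converges along subsequences to a solution $f_*e^{i\vartheta}$ of the limit equation, with $f_*$ bounded and nondecreasing. If $f_*=0$, then $f/f'(0)$ would converge to the Bessel function $2J_1$, which changes sign. So $f_*(\infty)=1$ and $f_*=f_0$. Monotonicity makes the convergence of $f$ uniform.

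Next, $(g,p,v)(r)\to0$ whenever $r\to\infty$ and $q\to0$. For $g$ this is clear. Testing the first equation in \eqref{prof} against a bump function gives $\int_{r-1}^{r+1}v^2\to0$. Since $v'\le q$ we get $v(r)\to0$, and the same equation gives $f'(r)\to0$.

Hence, for $r$ larger than a fixed number, $(g,p,v,s,\kappa,q)$ with $s=1/r$ is a small orbit of
\begin{gather*}
g'=-2p(1-g),\qquad p'=-g-p^2-sp+v^2+s^2-\kappa^2,\\
v'=qg-(s+2p)v,\qquad s'=-s^2,\qquad\kappa'=q'=0 .
\end{gather*}
At the origin, $(g,p)$ are hyperbolic variables with eigenvalues $\pm\sqrt2$, and the others are central. The orbit is therefore within $Ce^{-r}$ of a $C^5$ centre manifold. Let $N=|v|+s+\kappa$. On that manifold $g$, $p$ and the vector field are $O(N^2)$, uniformly in $q$. The first equation then gives $p=O(N^3)$, and the second determines $g$ up to $O(N^4)$. Thus, for $r\ge1$,
\begin{equation}\label{cm}
g=v^2+r^{-2}-\kappa^2+O(N^4),\qquad p=O(N^3),\qquad p'=O(N^4).
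\end{equation}
Since $g\ge0$, this gives $v\ge\kappa/2$ for $r\ge2/\kappa$. It also gives $g\le C(v^2+r^{-2})$, and $v^2\le C(\kappa^2+g)$ for large $r$. As $g$ decreases, the integral formula for $v$ gives $g\le Cv/(qr)$. Therefore
\begin{equation}\label{crude}
v\le C\Big(\kappa+\frac1{qr}\Big)=\frac C{q\rho}.
\end{equation}
Moreover $rV'\le qr^2g\le Cq(1+V^2)$, so $V\le Cq(1+\log r)$ as long as $q\log r$ is below a fixed small constant. For larger $r$ we have $1/q\le C\log\rho$, and we use \eqref{crude}. In both cases $v=O(q\rho^{-1+})$. Since $\kappa=O(\alpha^{1-})$, we get $N=O(\rho^{-1+})$, and \eqref{cm} gives \eqref{est}.

By \eqref{eqZ}, on $[1,1/\alpha]$,
$$
r(\log|Z|)'=qr^2(\fe-\kappa^2)\frac V{1+V^2}=O(qr^{-2+}+\alpha r),
$$
where we used $V\ge\kappa r/2$ for $r\ge2/\kappa$. So $\log|Z|$ is bounded. By \eqref{crude}, $V\le C/q$ there, so $h\ge q/C$. Finally $h^{-2}\le C(1+V^2)$, and integrating the first identity in \eqref{eqZ} against $dr/r$ gives \eqref{res}.
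\end{proof}

\section{The spectrum: proof of Theorem \ref{main}}\label{sec:spec}
Put $\tau=q+\e$. We split the half-plane $\re\lambda\ge0$ at $|\lambda|=\tau^{3/2}$. Inside this circle, mode $1$ is governed by the dispersion relation, and weighted energy estimates exclude the modes $m\ne\pm1$. Outside it, we show by compactness that there are no imaginary eigenvalues, and we conclude by continuation in $\e$. The proof of one technical lemma is deferred to Subsection \ref{sub:tech}.

\subsection{Differential equations for the eigenfunctions}
In mode $m$, let
$$
\cD=\partial_r^2+\Big(\frac1r+2p\Big)\partial_r-\frac{m^2}{r^2},\qquad X=v\partial_r+\frac{im}{r^2}.
$$
The eigenvalue problem for $W=(y,\phi)$ is
\begin{equation}\label{sys}
\begin{aligned}
\cD y-2X\phi-2f^2y&=\lambda\phi+\mu y,\\
\cD\phi+2Xy+2qf^2y&=-\lambda y+\mu\phi,
\end{aligned}
\end{equation}
with $\mu=\e\lambda$. For scroll waves $\mu=\e\lambda+\xi^2$, so we keep $\mu$ as an independent parameter. We denote the left-hand side by $\cL W$, and put $\cJ(y,\phi)=(\phi,-y)$ and $\cL_{\lambda,\mu}=\cL-\lambda\cJ-\mu$.

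We need two other forms of \eqref{sys}. The functions $u_\pm=fe^{\pm i\chi}(y\pm i\phi)e^{im\vartheta}$ satisfy
\begin{equation}\label{upm}
(\mu\mp i\lambda)u_\pm=\Delta u_\pm+\kappa^2u_\pm+(1\mp iq)\big((1-2f^2)u_\pm-f^2e^{\pm2i\chi}u_\mp\big).
\end{equation}
We call $W$ \emph{regular} if $u_\pm$ are bounded near the origin. Then $u_\pm$ are $C^1$ there, also in the presence of a bounded forcing in \eqref{upm}. In terms of $\psi=\phi+qy$, the system reads
\begin{align}
(\cD+2qX-2f^2+q\lambda-\mu)\,y&=(2X+\lambda)\psi,\label{eqy}\\
(\cD-2qX-q\lambda-\mu)\,\psi&=-(1+q^2)(2X+\lambda)y.\label{eqpsi}
\end{align}

\begin{lemma}\label{lem:ess}
Let $\e\le1$ and let $q$ be small. If $\re\lambda\ge0$ and $\lambda\neq0$, then $L-\lambda$ is Fredholm of index zero, on the whole space and in each mode. The set $\Sigma$ consists of isolated eigenvalues of finite multiplicity, with exponentially decaying eigenfunctions.
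\end{lemma}

\begin{proof}
In the variables $(y,\phi)$, the limits of $L-\lambda$ at infinity are the rotations of one operator with constant coefficients. Its symbol is singular at $\xi\in\R^2$ exactly when
\begin{equation}\label{symb}
(\lambda+2i\kappa\xi_1)^2+2q(\lambda+2i\kappa\xi_1)+(\mu+|\xi|^2)^2+2(\mu+|\xi|^2)=0 .
\end{equation}
Let $\lambda=i\omega$, $\mu=i\e\omega$ and $\omega'=\omega+2\kappa\xi_1$. The imaginary part of \eqref{symb} is $q\omega'+\e\omega(1+|\xi|^2)=0$, so $\omega\omega'\le0$. The real part then gives $2|\xi|^2\le\omega'^2+\omega^2\le4\kappa^2|\xi|^2$, so $\xi=0$. For large $|\xi|$ both roots $\lambda$ have negative real part, and by continuity this holds for all $\xi\ne0$. For $\xi=0$ the roots are $0$ and $-2\tau/(1+\e^2)$.

So the limit operators are invertible for the $\lambda$ in the statement, and the usual parametrix shows that $L-\lambda$ is Fredholm. Since $L$ is sectorial, the analytic Fredholm theorem gives the index and the discreteness. The limit of \eqref{sys} as $r\to\infty$ is hyperbolic, which gives the decay.
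\end{proof}

\subsection{The dispersion relation of the core}\label{sub:disp}
In this subsection $m=1$. Translations and Galilean boosts give two regular functions
\begin{equation}\label{TG}
T=\Big(p,\;v+\frac ir\Big),\qquad G=\Big(0,-\frac r2\Big),\qquad \cL T=0,\qquad\cL G=\cJ T .
\end{equation}
For regular $W$ we put $\fn(W)=u_-(0)$. Then $\fn(T)=2f'(0)$ and $\fn(G)=0$. We set
$$
\nu=1+iq,\quad \ell=\frac{q\lambda}{\alpha^2},\quad M=\frac\mu{\alpha^2},\quad\sigma=1+\ell+M,\quad z=\alpha^2\sigma,
$$
and $H=h\psi$, $Y=hy$, $\cP[H]=H'+\nu H/r$. By \eqref{eqZ}, $h''+h'/r=(\alpha^2-q^2r^{-2}-q^2\fe)h$. Hence \eqref{eqpsi} becomes a perturbed Bessel equation,
\begin{equation}\label{eqH}
H''+\frac{H'}r-\frac{\nu^2}{r^2}H=r^{iq}\big(r^{-iq}\cP[H]\big)'=zH+\cE_1,
\end{equation}
where
\begin{equation}\label{E1}
\cE_1=-q^2\fe H-2p(H'+qvH)-(1+q^2)\Big[2v(Y'+qvY)+\Big(\frac{2i}{r^2}+\lambda\Big)Y\Big].
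\end{equation}
We write $h$ times \eqref{eqy} as $Y''-2Y=\cE_2$.

Fix $B\ge2$. A \emph{scale} is a pair of small numbers $(\beta,\Lambda)$ with
$$
\beta\ge\alpha,\qquad\beta^2+\alpha^2/q\le\Lambda\le4\beta^{6/5}.
$$
The pair $(\lambda,\mu)$ is \emph{admissible} for this scale if
$$
|\lambda|+|\mu|\le\Lambda,\qquad\re z\ge0,\qquad B^{-1}\beta^2\le|z|\le B\beta^2 .
$$
When a scale is given we put $\rho=r/(1+\beta r)$. The bounds \eqref{est} remain true with this smaller $\rho$. For $r\ge1$ let
$$
[H]=|H|+\rho|H'|,\qquad[Y]=|Y|+|Y'|,\qquad|W|_r=[H]+\rho^{11/10}[Y].
$$
From \eqref{est} and $\Lambda\le4\rho^{-6/5}$ we obtain $|T|_r=O(\rho^{-1+})$ and, for admissible pairs,
\begin{equation}\label{err}
\begin{aligned}
\cE_1&=O(\rho^{-4+})[H]+O(\rho^{-1+})[Y]=O(\rho^{-21/10+})\,|W|_r,\\
\cE_2&=O(\rho^{-6/5})[H]+O(\rho^{-1+})[Y]=O(\rho^{-6/5})\,|W|_r .
\end{aligned}
\end{equation}
A \emph{broken solution} is a regular solution for $r\ne1/\beta$ such that $H$, $Y$ and $Y'$ are continuous at $r=1/\beta$. Only $H'$ may jump there.

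\begin{lemma}\label{lem:solve}
Fix $a>1$. Let $q$ and $\beta$ be small and let $(\lambda,\mu)$ be admissible. Suppose that $|F|\le1/r$ for $r\le1$ and $h|F|\le r^a\rho^{-2}$ for $r\ge1$. Then $\cL_{\lambda,\mu}W=F$ has a unique broken solution with $\fn(W)=0$ and $\sup_{r\ge1}r^{-a}|W|_r<\infty$. It depends analytically on $(\lambda,\mu)$, and
$$
|W|\le C/r\quad(r\le1),\qquad|W|_r\le Cr^a\quad(r\ge1).
$$
\end{lemma}

We define $W_{\lambda,\mu}$ as the sum of $T$ and the solution given by the lemma for $F=(\lambda\cJ+\mu)T$. It is a broken solution of \eqref{sys}, and
\begin{equation}\label{WT}
|W_{\lambda,\mu}-T|_r=O(\Lambda r^{1+}).
\end{equation}
By uniqueness, every regular solution of \eqref{sys} with $|W|_r$ bounded is a multiple of $W_{\lambda,\mu}$. We must therefore compute the jump of $H'$.

\begin{proposition}\label{prop:disp}
For each scale there is an analytic function $E$ of the admissible pairs, equal to the jump of $W_{\lambda,\mu}$ times a nonvanishing factor, such that
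\begin{equation}\label{disp}
E=\sigma^\nu-1-\nu\ell+M+o(q)\,M+O\big(q\alpha^{-2}\Lambda^{1.001}\big),
\end{equation}
uniformly as $q,\beta\to0$. If $\beta=\alpha$ and $M=0$, then $E$ vanishes to second order at $\ell=0$.
\end{proposition}

\begin{proof}
Let $R=\Lambda^{-0.49}$, so that $R<1/\beta$ and $\Lambda R^2=\Lambda^{0.02}$. By \eqref{TG} and uniqueness,
$$
W_{\lambda,\mu}=T+\lambda G+\mu W_1+W_2,
$$
where Lemma \ref{lem:solve} gives $W_1$ for $F=T$ and $W_2$ for $F=\lambda(\lambda\cJ+\mu)G$. Thus $|W_1|_r=O(r^{1+})$ and $|W_2|_r\le C\Lambda^2r^3$. If $\mu=0$, only $W_2$ can jump, and it has the factor $\lambda^2$. This proves the last assertion. We denote the $H$-components of the four terms by $H_T,H_G,H_1,H_2$, and that of their sum by $H$.

\emph{Step 1: the two explicit terms.} We have $H_T=Z/r+qhp$ and $H_G=-rh/2$. Since $Z-\bar Z=2ih$, equations \eqref{eqZ} and \eqref{est} give
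\begin{equation}\label{PTG}
\cP[H_T]=\frac{\alpha^2}{2iq}(\bar Z-Z)+O(\rho^{-4+}),\qquad\cP[H_G]=\frac1{2i}(\nu\bar Z-Z).
\end{equation}

\emph{Step 2: the term $W_1$.} We claim that
\begin{equation}\label{P1}
\cP[H_1](R)=-\frac{Z+\bar Z}{2iq}(R)+o(1).
\end{equation}
Let $D=\cP[H_1]-iq^{-1}\re Z$. The function $H_1$ satisfies \eqref{eqH} with $H_T$ added on the right. By \eqref{eqZ},
$$
r^{iq}\big(r^{-iq}\,iq^{-1}\re Z\big)'=Z/r+irh(\fe-\kappa^2).
$$
So, by \eqref{err}, $(r^{-iq}D)'=O(r^{-11/10+}+\beta^2r^{1+}+\kappa^2r)$ on $[1,R]$. Since $\kappa^2R^2\le q^{-1}(\alpha^2/q)^{0.02}\to0$, for each fixed $r\geq1$ we get
$$
|D(R)|\le|D(r)|+O(r^{-1/10+})+o(1).
$$

Along a subsequence, $W_1$ converges locally to a regular solution $(y_1,\phi_1)$ of $\cL W=T$ with $q=0$. For $q=0$ the operator $\cL$ is symmetric for the measure $f_0^2r\,dr$, and $T=(f_0'/f_0,i/r)$. In Green's formula on $(0,r)$ the boundary term at the origin vanishes, and the contribution of $y_1$ at $r$ is $O(r^{-2+})$. Hence
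$$
-if_0^2\Big(\phi_1'+\frac{\phi_1}r\Big)+O(r^{-2+})=\int_0^r\Big(f_0'^2+\frac{f_0^2}{t^2}\Big)t\,dt
=rf_0f_0'+\int_0^rf_0^2(1-f_0^2)\,t\,dt .
$$
The second equality comes from multiplying the equation of $f_0$ by $tf_0$. The last integral is the limit of $f^2V/q$. So $D(r)$ converges to a quantity of size $O(r^{-2+})$. As $r$ is arbitrary, \eqref{P1} follows.

Adding the four terms, we find at $r=R$
\begin{equation}\label{inner}
\cP[H]=\frac{\alpha^2}{2iq}\big[(1+\nu\ell-M)\bar Z-\sigma Z\big]+o(1)\mu+O(\Lambda^{1.02}).
\end{equation}
By \eqref{WT} and \eqref{PTG} we also have $\cP[H]=O(\Lambda^{1-})$ and $RH=Z+O(\Lambda^{0.02-})$ there.

\emph{Step 3: the far field.} Let
$$
\sK(r)=\frac2{\Gamma(\nu)}\Big(\frac{\sqrt z}2\Big)^\nu K_\nu(\sqrt z\,r),\qquad
\Upsilon(r)=\frac{\Gamma(1-iq)}{\Gamma(1+iq)}\Big(\frac{\alpha r}2\Big)^{2iq},
$$
where $K_\nu$ is the modified Bessel function. Then $r|\sK|\le Ce^{-\beta r/C}$. Since $K_1$ has no zeros in the right half-plane, $\sK(1/\beta)\ne0$. For $\beta r\le1$ the series of $K_\nu$ gives
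$$
r^\nu\sK=1+\frac{zr^2}{4iq}\Big(\frac{\sigma^{iq}\Upsilon}\nu-1\Big)+O\big((\beta r)^{4-}\big).
$$
The second term is $O((\beta r)^{2-})$, and the expansion may be differentiated. These bounds are uniform in $q$: for fixed $z$ each term is analytic in $q$ near $0$, and we apply the maximum principle on a small circle. So, at $r=R$,
\begin{equation}\label{outer}
R^\nu\sK=1+O(\Lambda^{0.02-}),\qquad
R^{iq}\cP[\sK]=\frac z{2iq}(\sigma^{iq}\Upsilon-1)+O(\Lambda^{1.02-}),
\end{equation}
and $\cP[\sK]=O(\Lambda^{1-})$.

The Wronskian $w=r(\sK\cP[H]-H\cP[\sK])$ vanishes at infinity, and $w'=r\sK\cE_1$ for $r\ne1/\beta$. By \eqref{err} and \eqref{WT},
$$
\int_R^\infty r|\sK\cE_1|\,dr=O(R^{-21/10+}+\Lambda R^{-1/10+})=O(\Lambda^{1.02}).
$$
Let $J$ be the jump of $H'$. Evaluating $w(R)$ with \eqref{inner} and \eqref{outer}, we get
\begin{equation}\label{jump}
R^{iq}\beta^{-1}\sK(1/\beta)\,J=\frac{\alpha^2}{2iq}\big[\sigma^\nu\Upsilon Z-(1+\nu\ell-M)\bar Z\big](R)+o(1)\mu+O(\Lambda^{1.01}).
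\end{equation}

\emph{Step 4: elimination of $\Upsilon$.} Apply \eqref{jump} with $\lambda=\mu=0$ and the smallest scale, $\beta=\alpha$ and $\Lambda=\Lambda_0:=\alpha^2+\alpha^2/q$. Since $W_{0,0}=T$ has no jump, $\Upsilon Z-\bar Z=O(\Lambda_0^{0.01})$ at $r=\Lambda_0^{-0.49}$. By \eqref{eqZ}, the derivative of $r^{-iq}(\Upsilon Z-\bar Z)$ is $O(qr^{-3+}+q\kappa^2r)$ up to that radius. Hence, for every scale,
$$
(\Upsilon Z-\bar Z)(R)=O(\Lambda_0^{0.01}+qR^{-2+})=O(q\Lambda^{0.001}).
$$
We insert this in \eqref{jump}, using $|\alpha^2\sigma^\nu|\le C\Lambda$, and multiply by $2iq/(\alpha^2\bar Z(R))$. This gives \eqref{disp}.
\end{proof}

We also need to know when a zero of $E$ gives a decaying solution.

\begin{lemma}\label{lem:decay}
Let $\beta=\alpha$, let $\ell,M$ be bounded and admissible, and suppose $E=0$. If $\re\sqrt\sigma-1>C\kappa^2(|\ell|+|M|)^2$ with $C$ large, then $W_{\lambda,\mu}$ decays exponentially.
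\end{lemma}

\begin{proof}
The spatial exponents of \eqref{sys} at infinity are obtained from \eqref{symb}. Two are close to $\pm\sqrt2$. The other two are $\alpha\zeta_\pm$, where $\zeta_\pm$ solve
$$
\sigma-(\zeta-1)^2+\tfrac12\kappa^2(\ell+2\zeta)^2+\tfrac12\alpha^2(M-\zeta^2)^2=0 .
$$
Thus $\zeta_+=1+\sqrt\sigma+O(\kappa^2)$ and $\zeta_-=1-\sqrt\sigma+O(\kappa^2(|\ell|+|M|)^2)$. By Perron's theorem, the exponential growth rate of a solution is the real part of one of these exponents. Since $h=e^{-\alpha r+o(r)}$, the rate of $W_{\lambda,\mu}$ is at most $\alpha$. So it is at most $\alpha\re\zeta_-<0$.
\end{proof}

\subsection{Small eigenvalues in the first mode}\label{sub:one}
Now let $\mu=\e\lambda$ and $\tau\to0$. Put
$$
\delta=\sigma-1=\frac{\tau\lambda}{\alpha^2},\qquad\gamma=\frac\e\tau\in(0,1),\qquad x=\frac{4\gamma}q,
$$
so that $\ell=(1-\gamma)\delta$ and $M=\gamma\delta$.

\begin{lemma}\label{lem:mid}
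Fix $\delta_0>0$. For small $\tau$, mode $1$ has no eigenvalue with $\re\lambda\ge0$, $|\lambda|\le\tau^{3/2}$ and $|\delta|\ge\delta_0$.
\end{lemma}

\begin{proof}
Suppose there are such eigenvalues along a sequence $\tau\to0$. Take $\beta^2=|z|=|\alpha^2+\tau\lambda|$ and $\Lambda=2|\lambda|+\beta^2+\alpha^2/q$. Since $|\lambda|^{5/3}\le\tau|\lambda|\le\beta^2$, this is a scale, $(\lambda,\mu)$ is admissible, and $\beta\to0$. We have $q\alpha^{-2}\Lambda\le C(1+(1-\gamma)|\delta|)$, and therefore $\Lambda^{0.001}/|\delta|=o(q)$. Dividing $E=0$ by $\nu\delta$ gives
\begin{equation}\label{eqI}
I:=\int_0^1(1+t\delta)^{iq}\,dt=1-\gamma-\frac\gamma\nu+o(q)+O(\Lambda^{0.001})(1-\gamma).
\end{equation}
By Theorem \ref{known}, $\alpha^{-2iq}=-1+O(q)$. Also $t\beta^2\le\alpha^2|1+t\delta|\le\beta^2$. So $I=-1+O(q|\log\beta|)$, and \eqref{eqI} gives $1-\gamma=O(q|\log\beta|)$. The last term of \eqref{eqI} is then $o(q)$, and
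$$
\im I=q\gamma+o(q).
$$
On the other hand $0\le q\log|1+t\delta|\le\pi-2q|\log\beta|+O(q)$, so
$$
\im I\ge\frac qC\int_0^1\min\big(\log|1+t\delta|,\,|\log\beta|\big)\,dt .
$$
It follows that $\delta$ is bounded. Then $I=1+O(q)$, so $\gamma=O(q)$ by \eqref{eqI}, and $\im I=o(q)$. Since $|1+t\delta|^2\ge1+t^2\delta_0^2$, this contradicts the last inequality.
\end{proof}

For $|\ell|,|M|<1/4$ we use the scale $\beta=\alpha$, $\Lambda=3\alpha^2/q$. The remainder in \eqref{disp} is then analytic and $o(q)$. On $M=0$ it is exponentially small and vanishes to second order at $\ell=0$. By the Schwarz lemma it equals $Me_1+\ell^2e_2$, with analytic functions $e_1=o(q)$ and $e_2=o(q^2)$. Therefore
\begin{equation}\label{Eloc}
E=(1+\delta)^\nu-1-\nu\delta+(1+\nu+e_1)M+e_2\ell^2 .
\end{equation}
We divide by $iq\nu\delta/2$ and use $i(1+\nu)/(2\nu)=i+q/2+O(q^2)$. For $\delta\ne0$, the equation $E=0$ becomes
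\begin{equation}\label{root}
\Phi_q(\delta)+o(q)\,\delta=\Big(i+\frac q2+o(q)\Big)x,
\end{equation}
where
$$
\Phi_q(\delta)=\frac{2\big((1+\delta)^\nu-1-\nu\delta\big)}{iq\nu\delta}=\delta+\frac{\nu-2}3\,\delta^2+O(\delta^3).
$$
All terms in \eqref{root} are analytic for complex $|\delta|\le1/5$ and $|x|\le1$, and $\Phi_q$ converges there as $q\to0$. By the implicit function theorem there are $x_0,\delta_1>0$, independent of $q$, such that for $|x|\le x_0$ equation \eqref{root} has exactly one root $\delta(x)$ with $|\delta|\le\delta_1$. This root is simple, and
\begin{equation}\label{deltax}
\frac{\delta(x)}x=i+\frac q2+o(q)-\Big(\frac13+o(1)\Big)x+O(x^2)
\end{equation}
is the Taylor expansion of a uniformly bounded analytic function. After decreasing $x_0$, the real part of this function has derivative at most $-1/4$ on $[0,x_0]$. So it has exactly one zero there, namely $x_*=\frac32q(1+o(1))$.

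Since $x=4\e/(q(q+\e))$ increases with $\e$, the value $x_*$ defines $\e_*=\frac38q^3(1+o(1))$. We put $\lambda_1=\alpha^2\delta(x)/\tau$. If $\e\le q^3$, then $x\le4q$ and $\tau=q(1+O(q^2))$, so \eqref{deltax} gives \eqref{lam1}. In that range
$$
\re\sqrt{1+\delta}-1=x\Big(\frac q4-\frac x{24}+o(q)\Big)\ge\frac{qx}{13},
$$
so $\lambda_1$ is an eigenvalue by Lemma \ref{lem:decay}. This proves part (i) of Theorem \ref{main}.

Any root of \eqref{root} with $\gamma\in(0,1)$ and $|\delta|\le1/5$ satisfies $x\le C|\delta|$. We apply Lemma \ref{lem:mid} with $\delta_0=\min(\delta_1,x_0/C)$ and conclude that \emph{the only possible point of $\Sigma$ in mode $1$ with $|\lambda|\le\tau^{3/2}$ is $\lambda_1$, and it occurs exactly when $\e\le\e_*$.}

Its eigenspace in mode $1$ is spanned by $W=W_{\lambda,\e\lambda}$. Suppose that $\cL_{\lambda,\e\lambda}\tilde W=(\cJ+\e)W$ has a solution in the domain of $L$. Subtracting a multiple of $W$, we may assume $\fn(\tilde W)=0$. By uniqueness in Lemma \ref{lem:solve}, $\tilde W=\frac d{d\lambda}W_{\lambda,\e\lambda}$. This derivative then has no jump, which contradicts the simplicity of the root. So $\lambda_1$ is algebraically simple in mode $1$.

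\subsection{Small eigenvalues in the other modes}
Part (ii) of the next lemma includes a constant forcing, which is needed in Section \ref{sec:bif}.

\begin{lemma}\label{lem:other}
Let $\tau$ be small, $\re\lambda\ge0$ and $|\lambda|\le\tau^{3/2}$. Let $W$ be regular, with $W$ and $W'$ of polynomial growth.
\begin{enumerate}[(i)]
\item If $|m|\ge2$ and $\cL_{\lambda,\e\lambda}W=0$, then $W=0$.
\item If $m=0$ and $\cL_{\lambda,\e\lambda}W=\varpi\,(1,\e)$ for a constant $\varpi$, then $y=0$, $\phi$ is constant and $\lambda\phi+\varpi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the norm and inner product of $L^2(\mathfrak m\,dr)$ with $\mathfrak m=rf^2h^2$, for which $\cD-2qv\partial_r$ is symmetric. We write $|\nabla y|^2=|y'|^2+m^2|y|^2/r^2$. Near the origin $\mathfrak m$ is comparable to $r^3$, so Hardy's inequality gives
\begin{equation}\label{hardy}
\|y\|+\|y/r\|\le C(\|y'\|+\|fy\|).
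\end{equation}
For $t\ge r\ge1/\alpha$ we have $\mathfrak m(t)\le C\mathfrak m(r)e^{-\alpha(t-r)/2}$. By Young's inequality,
\begin{equation}\label{poinc}
\alpha\,\|\psi-\psi(1/\alpha)\|_{r\ge1/\alpha}\le C\|\psi'\|.
\end{equation}
Finally $(\mathfrak mv)'=q\mathfrak m\tilde g$, where $\tilde g=g-2v^2$ satisfies $|\tilde g|\le C((1+r)^{-3/2}+\alpha)$ and $\|\tilde g\|\le C$. So
\begin{equation}\label{ibp}
|\langle vy',\psi\rangle|\le Cq\,\|y\|\,\big(\|\psi'\|+\|\tilde g\psi\|\big).
\end{equation}

(i) Let $\cN^2=\|\nabla\psi\|^2+\|\nabla y\|^2+2\|fy\|^2$. Applying \eqref{poinc} to $\psi$ times a cut-off between $1/\alpha$ and $2/\alpha$ gives $\alpha\|\psi\|\le C\cN$. So $\|\tilde g\psi\|\le C\cN$, and \eqref{ibp} is $O(q)\cN^2$. Testing \eqref{eqpsi} with $\psi$ gives
$$
\tau|\lambda|\,\|\psi\|^2\le C\cN^2+C|\lambda|\,\|\psi\|\,\cN .
$$
Since $|\lambda|/\tau\to0$, we get $|\lambda|\,\|\psi\|=o(1)\cN$. We now test \eqref{eqy} with $y$ and \eqref{eqpsi} with $\psi$, and add the real parts:
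\begin{equation}\label{form}
\cN^2-4|m|\,\|y/r\|\,\|\psi/r\|\le o(1)\,\cN^2 .
\end{equation}
For $|m|\ge3$ the left-hand side is at least $\cN^2/3$. For $|m|=2$ it equals
$$
\|\psi'\|^2+\|y'\|^2+2\|fy\|^2+4\big(\|\psi/r\|-\|y/r\|\big)^2,
$$
which is at least $\cN^2/C$ by \eqref{hardy}. Hence $\cN=0$.

(ii) The forcing adds $\varpi$ to the right-hand side of \eqref{eqy} and $\tau\varpi$ to that of \eqref{eqpsi}. Write $\psi=\psi_0+\psi_\perp$, where $\psi_0$ is the mean of $\psi$ for the weight $\mathfrak m$. We first show that
\begin{equation}\label{hardy0}
\|\tilde g\psi_\perp\|\le Cq^{-1}\|\psi'\|.
\end{equation}
Let $\psi_1=\psi-\psi(1/\alpha)$. By \eqref{res}, $|\psi_1|\le Cq^{-1}\|\psi'\|$ on $[1,1/\alpha]$. Hardy's inequality on $(0,1)$ and \eqref{poinc} then give \eqref{hardy0} for $\psi_1$, and also
$$
\|\psi_1\|\le C\big(q^{-1}\|1\|+\alpha^{-1}\big)\|\psi'\|.
$$
Since $\|1\|\ge q/(C\alpha)$ by Lemma \ref{lem:prof}, the mean of $\psi_1$ is $O(q^{-1})\|\psi'\|$. This proves \eqref{hardy0}.

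Let $\cN_y=\|y'\|+\|fy\|$ and $\cN_\psi^2=\|\psi'\|^2+\tau|\lambda|\,\|\psi_\perp\|^2$, so that $|\lambda|\,\|\psi_\perp\|\le\tau^{1/4}\cN_\psi$. We test \eqref{eqpsi} with $\psi_\perp$. Using $\re\lambda\ge0$, \eqref{ibp} and \eqref{hardy0}, we get $\cN_\psi\le C\cN_y$. Testing it with $1$, and using $\|v\|=O(\alpha^{0-})$, we get
$$
\|\lambda\psi_0+\varpi\|\le\frac C\tau\Big(\frac{\|v\|}{\|1\|}+|\lambda|\Big)\cN_y=o(1)\cN_y .
$$
Testing \eqref{eqy} with $y$ now gives
$$
\cN_y\le C\big(q\|\psi'\|+|\lambda|\,\|\psi_\perp\|+\|\lambda\psi_0+\varpi\|\big)=o(1)\cN_y .
$$
So $\cN_y=\cN_\psi=0$ and $\lambda\psi_0+\varpi=0$.
\end{proof}

\subsection{The rest of the imaginary axis}
The limit $q=\e=0$ of \eqref{eqU} is the Gross--Pitaevskii equation. We need its vortex to have no embedded eigenvalues. For $m=0$ this was proved by Collot, Germain and Pacherie \cite{CGP}. Like them, we follow a distinguished solution between infinity and the origin.

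\begin{lemma}\label{lem:emb}
Let $q=\mu=0$, $f=f_0$ and $\lambda=i\omega$ with $\omega>0$. In every mode, a regular solution of \eqref{sys} with $u_\pm\in L^2$ is zero.
\end{lemma}

\begin{proof}
With $\varphi=i\phi$ and $\omega_m=\omega+2m/r^2$, the system is real:
$$
\cD y=2f^2y+\omega_m\varphi,\qquad\cD\varphi=\omega_my .
$$
The limit matrix $\left(\begin{smallmatrix}2&\omega\\ \omega&0\end{smallmatrix}\right)$ has one negative and one positive eigenvalue, and the latter has a positive eigenvector. We apply Levinson's theorem to $\sqrt rf\,(y,\varphi)$. A nonzero $L^2$ solution decays exponentially and, after multiplication by a constant, is real with $y,\varphi>0$ and $y',\varphi'<0$ for large $r$.

Let $(r_*,\infty)$ be the interval where $\omega_m>0$. On it, $rf^2y'$ and $rf^2\varphi'$ are increasing as long as $y,\varphi>0$. So these signs persist down to $r_*$.

If $m\ge0$, then $r_*=0$ and $rf^2y'$ stays below a negative constant as $r\to0$. This contradicts regularity.

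If $m<0$, then $|\omega_m|\le2|m|/r^2$ on $(0,r_*)$. For $m\le-2$ it follows that $rf^2(yy'+\varphi\varphi')$ is nondecreasing there. But it vanishes at $0$ and is negative at $r_*$.

For $m=-1$ we use $\cL T=0$, that is, $\cD p=2f^2p-2r^{-3}$ and $\cD(r^{-1})=-2pr^{-2}$. Let
$$
w=rf^2\big(p|y|'-p'|y|+r^{-1}|\varphi|'+r^{-2}|\varphi|\big).
$$
By Kato's inequality, $w'\ge rf^2(2r^{-2}-|\omega_m|)(p|\varphi|+|y|/r)\ge0$ on $(0,r_*)$. On $(r_*,\infty)$ the same holds with $\omega_m$ in place of $-|\omega_m|$, so $w'>0$ there. But $w$ vanishes at $0$ and at $\infty$.
\end{proof}

\begin{proposition}\label{prop:imag}
For small $\tau$, $L$ has no eigenvalue $i\omega$ with $\omega\in\R$ and $|\omega|\ge\tau^{3/2}$.
\end{proposition}

\begin{proof}
Suppose there are such eigenvalues along a sequence $\tau\to0$, each with an eigenfunction in some mode $m$. We may assume $\omega>0$, and we pass to subsequences freely. Multiply \eqref{upm} by $\bar u_\pm$, add, integrate and take imaginary parts. The coupling terms cancel, and
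\begin{equation}\label{sympl}
\int(1-2g)\big(|u_-|^2-|u_+|^2\big)\,dx=-\frac{\e\omega}q\int\big(|u_+|^2+|u_-|^2\big)\,dx\le0 .
\end{equation}

\emph{Step 1: $\omega$ is bounded.} If $\omega\to\infty$, then \eqref{upm} gives $\|u_+\|_{L^2}\le C\omega^{-1}\|u_-\|_{L^2}$ and $\|(\Delta+\zeta)u_-\|_{L^2}\le C\|u_-\|_{L^2}$, where $\zeta=\omega-i\e\omega-i$. We use Agmon's bound \cite{Ag}
$$
\|\langle x\rangle^{-1}(\Delta+\zeta)^{-1}\langle x\rangle^{-1}\|_{L^2\to L^2}\le C|\zeta|^{-1/2},\qquad|\zeta|\ge1,\ \zeta\notin\R .
$$
Since $|\im\zeta|\ge1$, the resolvent identity gives $\|\langle x\rangle^{-1}(\Delta+\zeta)^{-1}\|\le C\omega^{-1/4}$. With \eqref{est} we obtain $\int g|u_-|^2=o(1)\int|u_-|^2$, which contradicts \eqref{sympl}. So $\omega\to\omega_0<\infty$.

\emph{Step 2: there is a nonzero limit.} In the rest of the proof, norms and inner products are those of $L^2((1,\infty),f^2r\,dr)$. Let
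$$
\cN^2=\|\nabla y\|^2+\|\nabla\phi\|^2+\|y\|^2+\omega\|\phi\|^2,
$$
and normalize by $\cN+\|(u_+,u_-)\|_{L^2(|x|<2)}=1$. By elliptic regularity $u_\pm$ converge in $C^2_{\rm loc}$ to a solution of \eqref{upm} with $q=\mu=0$ and $\lambda=i\omega_0$.

Suppose that the limit is zero. Then $\cN\to1$, and all boundary terms at $r=1$ tend to zero. We have
$$
|X\phi|\le(v+1/r)|\nabla\phi|,\qquad|\phi|\le C(1+\log r)^{1/2},\qquad q\|\phi\|\le\tau^{1/4}.
$$
Hence $\|X\phi\|$ and $\|g\phi\|$ tend to zero, and so does $\langle Xy,\phi\rangle$ after an integration by parts. Let $S=\im\langle\phi,y\rangle$. Since $|u_-|^2-|u_+|^2=4f^2\im(\phi\bar y)$, inequality \eqref{sympl} gives $S\le o(1)$. Testing the two equations in \eqref{sys} with $y$ and $\phi$, and taking real parts, gives
$$
\|\nabla y\|^2+2\|fy\|^2=\omega S+o(1),\qquad\|\nabla\phi\|^2=\omega S+o(1).
$$
So both left-hand sides tend to zero. Testing the first equation with $\phi$ and taking imaginary parts now gives $\omega\|\phi\|^2=2S+o(1)$. Hence $\cN\to0$, a contradiction.

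So the limit is nonzero, and we may assume that $m$ is fixed. If $\omega_0>0$ the limit is in $L^2$, which Lemma \ref{lem:emb} forbids. Thus $\omega\to0$. Note that $\tau\le\omega^{2/3}$, and that $h\to1$ uniformly for $r\le2\omega^{-2}\le 2q^{-3}$.

\emph{Step 3: $|m|\ne1$.} If $|m|\ge2$, we test the limit equation with cut-offs of the limit solution. This shows that the left-hand side of \eqref{form}, with $h=1$, is nonpositive. So the limit is zero, a contradiction.

If $m=0$, the limit has $y=0$ and $\phi$ equal to a nonzero constant. By \eqref{eqpsi},
$$
(rf^2h^2\psi')'=rf^2h^2\big[\tau\lambda\psi-(1+q^2)(2vy'+\lambda y)\big].
$$
Integrating from $0$ and using $\cN\le1$, we get $\psi'=O(\omega+qr^{-1+})$ on $[1,\omega^{-3/4}]$. So $|\psi|$ is bounded below on this interval, and $\omega\|\psi\|^2\to\infty$. This contradicts $\cN\le1$.

\emph{Step 4: $|m|=1$.} By conjugation we may take $m=1$ and $\lambda=\pm i\omega$. Since $|\phi|^2\le C\|\nabla\phi\|^2$ in this mode, and likewise for $y$, $W$ is uniformly bounded for $r\ge1$. Let $n=\fn(W)/\fn(T)$, which is bounded.

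We apply Lemma \ref{lem:solve} to the operator $\cL=\cL_{0,0}$, with $\beta=\alpha$. From $\cL(W-nT)=(\lambda\cJ+\mu)W$ we first get $|W-nT|_r\le C\omega r^2$. Inserting this in the right-hand side gives $|W-nT|_r=O(\omega r^{1+}+\omega^2r^4)$. Next,
$$
\cL(W-nT-n\lambda G)=n\mu T+(\lambda\cJ+\mu)(W-nT)
$$
gives $|W-nT-n\lambda G|_r=O(\e\omega r^{1+}+\omega^2r^{3+}+\omega^3r^6)$. At $R=\omega^{-3/8}$, using \eqref{PTG}, we find
\begin{equation}\label{magnus}
\cP[H](R)=-n\lambda+o(\omega).
\end{equation}

We now estimate the same quantity from outside. Testing the first equation in \eqref{sys} with a cut-off of $y$ gives
$$
\|y\|_{r\ge R}+\|y'\|_{r\ge R}=O(R^{-1+}+\omega^{1/2})=O(R^{-1+}).
$$
Since $\cN\le1$, there is $R'\in[\omega^{-2},2\omega^{-2}]$ with $|\cP[H](R')|\le C\omega^2$. We integrate \eqref{eqH} over $[R,R']$, using \eqref{E1}, $|z|\le2\tau\omega$ and the Cauchy--Schwarz inequality:
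$$
\cP[H](R)=O\Big(\omega^2+R^{-3+}+qR^{-2+}+\big(\tau\omega^{1/2}+\omega R^{-1+}\big)|\log\omega|^{1/2}\Big)=o(\omega).
$$
By \eqref{magnus}, $n\to0$. Then $W\to0$ locally, which contradicts Step 2.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Choose $\e_0$ so that all the preceding results hold for $q,\e\le\e_0$. Subsection \ref{sub:one} and Lemma \ref{lem:other} determine the part of $\Sigma$ in $|\lambda|\le\tau^{3/2}$. Together with Proposition \ref{prop:imag}, they show that $L$ has no spectrum on the boundary of
$$
\mathcal H_\e=\{\re\lambda\ge0,\ |\lambda|\ge\tau^{3/2}\}.
$$
For fixed $q$, the operator $L$ is sectorial, locally uniformly in $\e>0$. By Lemma \ref{lem:ess}, the number of eigenvalues in $\mathcal H_\e$, counted with multiplicity, is therefore independent of $\e\in(0,\e_0]$.

We compute this number at $\e=\e_0$, letting $q\to0$. By Lemma \ref{lem:prof}, the functions $v$, $v'+v/r$ and $f-f_0$ tend to zero uniformly. After conjugation by $\exp(i\int_0^rv)$, the operator $L$ therefore converges in the norm of $\mathcal B(H^2,L^2)$ to $(\e_0+\cJ)^{-1}\mathcal A$. Here $-\mathcal A$ is the Hessian of the Ginzburg--Landau energy at $f_0e^{i\vartheta}$, which is nonnegative \cite{DFK}. As $\cJ$ is skew, for $\re\lambda\ge0$ we have
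$$
\re\big[\bar\lambda\,\langle(\lambda(\e_0+\cJ)-\mathcal A)u,u\rangle\big]\ge\e_0|\lambda|^2\|u\|^2,
$$
and similarly for the adjoint. So the limit operator has no spectrum with $\re\lambda\ge0$ and $|\lambda|\ge\e_0^{3/2}$. It is sectorial, so its resolvent is uniformly bounded there from $L^2$ to $H^2$. Hence $L$ has no spectrum in $\mathcal H_{\e_0}$ if $q\le q_0$, with $q_0$ small. This proves (ii) and (iii).

For (iv), the equation for $U-U_0$ is semilinear parabolic, with a smooth nonlinearity on $H^2$. The spectrum in $\re\lambda>0$ is the isolated pair $\lambda_1,\bar\lambda_1$. So there is a nonstationary solution $U(t)$, $t\le0$, with $U(t)-U_0\to0$ in $H^2$ as $t\to-\infty$, see \cite[Chapter 5]{He}. We may assume that $U(0)$ is not an equilibrium. The set of rotated and translated spirals consists of equilibria and is closed in $L^\infty$, so its distance $\eta_0$ from $U(0)$ is positive. The initial data $U(t)$, with $t\to-\infty$, prove (iv). \qed

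\subsection{Proof of Lemma \ref{lem:solve}}\label{sub:tech}
We solve separately for $r\ge R_0$ and $r\le R_0$, with $R_0$ large and fixed, and then match.

\emph{The outer problem.} With $F=(F_1,F_2)$, the equations are
$$
H''+\frac{H'}r-\Big(\frac{\nu^2}{r^2}+z\Big)H=\cE_1+h(F_2+qF_1),\qquad Y''-2Y=\cE_2+hF_1 .
$$
Consider the first equation with a given right-hand side bounded by $r^a\rho^{-2}$, and zero Cauchy data at $R_0$. On $[R_0,1/\beta]$ we have $|z|r^2\le B$. Variation of constants with $r^{\pm\nu}$ and Gronwall's lemma give $[H]\le Cr^a$, because $a>1$. On $[1/\beta,\infty)$ we solve the Dirichlet problem with the value $H(1/\beta)$ just obtained. In the variable $\beta r$ this is a Bessel equation on $[1,\infty)$ with parameters in a compact set, and its decaying solution does not vanish at $1$. So there is a unique solution of polynomial growth, and again $[H]\le Cr^a$.

Consider the second equation with a right-hand side bounded by $r^a\rho^{-11/10}$, and $Y(R_0)=0$. Its exponentially decaying Green function gives a unique solution of polynomial growth, with $[Y]\le Cr^a\rho^{-11/10}$.

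These constants do not depend on $R_0$. By \eqref{err}, the terms $\cE_1,\cE_2$ then define an operator of size $O(R_0^{-1/10+})$ for the norm $\sup_{r\ge R_0}r^{-a}|W|_r$. We fix $R_0$ so that it is a contraction. Thus $F$ and the three numbers $H(R_0)$, $H'(R_0)$, $Y(R_0)$ determine a unique outer solution, with uniform bounds and analytic dependence on $(\lambda,\mu)$.

\emph{The inner problem.} In mode $1$ the functions $u_+$ and $u_-$ have angular indices $2$ and $0$. The regular solutions of the homogeneous system therefore form a plane, parametrized by $u_-(0)$ and the coefficient of $r^2e^{2i\vartheta}$ in $u_+$. Let $S$ be the solution for which these numbers are $0$ and $-1$. The forcing in \eqref{upm} is bounded near the origin. Solving a Dirichlet problem on a small disc, and subtracting a homogeneous solution, gives a regular particular solution $W_p$ with $\fn(W_p)=0$ and uniform bounds on $(0,R_0]$. The general regular solution with $\fn=0$ is $W_p+tS$, $t\in\C$.

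\emph{Matching.} The values of $H,H',Y$ at $R_0$ determine the outer solution, and it remains to match $Y'(R_0)$. This is one linear equation for $t$, with a uniformly bounded right-hand side. We must show that the coefficient of $t$ is bounded away from zero.

If not, it tends to zero along a sequence $q,\beta\to0$. The outer solutions determined by $S$ are $O(r^a)$ uniformly. In the limit their full Cauchy data at $R_0$ agree with those of $S$. So the solution $S$ of the system with $q=\lambda=\mu=0$ has polynomial growth.

We exclude this by factoring out the translation mode, as is customary in the stability theory of the vortex \cite{DFK}. Let $a_\pm=f_0/r\mp f_0'$. Both are positive, since $(r^3(f_0/r)')'=-r^2(1-f_0^2)f_0<0$, and $ra_\pm\to1$ at infinity. For $T$ we have $u_+=-a_+e^{2i\vartheta}$ and $u_-=a_-$. For $S$ we write $u_+=-a_+s_+e^{2i\vartheta}$ and $u_-=a_-s_-$. Then $s_+(0)>0=s_-(0)$, and \eqref{upm} becomes
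$$
(ra_\pm^2s_\pm')'=\pm\,rf_0^2a_+a_-\,(s_+-s_-).
$$
The difference $s=s_+-s_-$ satisfies
$$
s'(r)=\frac{a_+^{-2}+a_-^{-2}}r\int_0^rtf_0^2a_+a_-\,s\,dt .
$$
So $s$ is positive and increasing, and $s'(r)\ge s(r-1)/C$ for large $r$. Thus $s$ grows exponentially, a contradiction. \qed

\section{Meandering and scroll waves: proof of Theorems \ref{meander} and \ref{scroll}}\label{sec:bif}

\subsection{Proof of Theorem \ref{meander}}
Here $q$ is fixed, and constants may depend on it. The essential spectrum of $L$ reaches the imaginary axis only at the origin. In the ansatz \eqref{mrw} this affects only mode $0$, and there we allow the asymptotic wavenumber to change.

Let $\mathcal R=\partial_\vartheta-i$, and let $\Pi$ be the projection onto functions of the form $F(r)e^{i\vartheta}$. The function \eqref{mrw} solves \eqref{eqU} if the right-hand side of \eqref{eqU}, evaluated at $U_s$, equals $(\e-i)(i\varpi+\Omega\mathcal R)U_s$. We look for
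$$
U_s=e^{\Theta(r)}(U_0+u),\qquad\Pi u=0,
$$
with $\Theta$ complex. Let $\mathcal C(u)=|U_0+u|^2(U_0+u)-f^2U_0$. The equation is equivalent to $\mathcal F_0=\mathcal F_\perp=0$, where
\begin{align*}
\mathcal F_0={}&\Delta\Theta+2(p+iv)\Theta'+\Theta'^2-(1+i\e)\varpi\\
&-(1-iq)\big[(e^{2\re\Theta}-1)f^2+e^{2\re\Theta}\,\Pi\mathcal C(u)/U_0\big],\\
\mathcal F_\perp={}&\Delta u+2\Theta'\partial_ru+(\Delta\Theta+\Theta'^2+\kappa^2+1-iq)u\\
&-(1-iq)e^{2\re\Theta}(1-\Pi)\mathcal C(u)-(\e-i)(i\varpi+\Omega\mathcal R)u .
\end{align*}
We use the real Banach spaces
\begin{align*}
\mathcal X_0&=\{\Theta\in C^2(0,\infty):\ \im\Theta(0)=0,\ |\re\Theta|+f^{-1/2}|\Theta'|+f^{1/2}|\Theta''|\in L^\infty\},\\
\mathcal Y_0&=\{F\in C(0,\infty):\ f^{1/2}F\in L^\infty\},\\
\mathcal X_\perp&=\{u\in H^2:\ \mathcal Ru\in L^2,\ \Pi u=0\},\qquad
\mathcal Y_\perp=\{u\in L^2:\ \Pi u=0\}.
\end{align*}
The function $\Pi\mathcal C(u)$ lies in $H^2\subset C^{1/2}$ and vanishes at the origin, so $\Pi\mathcal C(u)/U_0\in\mathcal Y_0$. Also $f^{-1/2}u\in L^2$ for $u\in H^2$. Therefore $(\mathcal F_0,\mathcal F_\perp)$ is an analytic map of $(\Theta,u,\varpi,\e,\Omega)\in\mathcal X_0\times\mathcal X_\perp\times\R^3$ into $\mathcal Y_0\times\mathcal Y_\perp$. It vanishes at $(\Theta,u,\varpi)=0$ for all $(\e,\Omega)$. At $(\e_*,\Omega_*)$ its linearization has two diagonal blocks.

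With $\Theta=y+i\phi$, the first block is $(\Theta,\varpi)\mapsto\cL(y,\phi)-\varpi(1,\e)$ in mode $0$. This is a first order system for $(y,y',\phi')$. Its characteristic polynomial at infinity is $\zeta^3-(2-4\kappa^2)\zeta+4\alpha$, which has one negative and two positive roots. For a given right-hand side in $\mathcal Y_0$, the solutions with $\Theta'=O(r^{1/2})$ at the origin are determined by $(y(0),\varpi)$, through a Volterra equation. Boundedness at infinity imposes two linear conditions on these two numbers. By Lemma \ref{lem:other}(ii) with $\lambda=0$, the homogeneous problem has only the zero solution. So this block is an isomorphism from $\mathcal X_0\times\R$ onto $\mathcal Y_0$.

The second block is $(\e-i)(L-\Omega_*\mathcal R)$. The space $\mathcal Y_\perp$ is the orthogonal sum over $m\ge1$ of the real parts of the modes $m$, and on the $m$-th summand $L-\Omega_*\mathcal R$ acts as $L-im\Omega_*$. By Theorem \ref{main}(iii) this is invertible for $m\ge2$. Since $L$ is sectorial, for large $m$ the inverse is $O(1)$ from $L^2$ to $H^2$ and $O(1/m)$ on $L^2$. These inverses therefore sum to a bounded operator into $\mathcal X_\perp$. For $m=1$ the kernel and the cokernel have complex dimension one.

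We conclude as in the Hopf theorem of Crandall and Rabinowitz \cite{CR}. Let $u_*\ne0$ be in the kernel. Put $(\Theta,\varpi,u)=s(\Theta_1,\varpi_1,u_*+u_1)$, with $u_1$ in a closed complement of the kernel, and divide the equations by $s$. At $s=0$, a variation $(\dot\e,\dot\Omega)$ changes $(L-\Omega\mathcal R)u_*$ by $(\lambda_1'(\e_*)\dot\e-i\dot\Omega)u_*$ modulo the range, in the complex structure of mode $1$. Since $\lambda_1$ is simple and $\re\lambda_1'(\e_*)\ne0$, these vectors span the cokernel. The implicit function theorem gives an analytic branch with
$$
\Theta=O(s^2),\qquad\varpi=O(s^2),\qquad u=su_*+O(s^2).
$$

The function $U_s$ is a bounded $H^2_{\rm loc}$ solution of an elliptic equation. So it is smooth, and $U_s\to U_0$ in $C^1_{\rm loc}$. Its zeros are those of $U_0+u$, and they lie near the origin, which is a nondegenerate zero of $U_0$. Hence there is exactly one, at a distance comparable to $|u(0)|$. Since $\fn(W_{\lambda,\mu})=2f'(0)\ne0$, we have $u_*(0)\ne0$. This proves (i).

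As $r\to\infty$, $u\to0$ uniformly. So $(\re\Theta,\Theta')$ is a small bounded solution of an asymptotically autonomous system. The only small bounded orbit of the limit system is a hyperbolic equilibrium near zero, so $(\re\Theta,\Theta')$ converges to it. This proves (ii), with $F_se^{i\vartheta}=e^\Theta U_0$. \qed

\subsection{Proof of Theorem \ref{scroll}}
It suffices to treat a sequence $q\to0$ with $\e/q^2\to\hat\e\in[0,3/4]$. We take $\mu=\e\lambda+\xi^2$ and $\xi^2=q\alpha^2\hat\xi$, with $\hat\xi>0$ fixed. Then $M=q(\hat\e\ell+\hat\xi+o(1))$. We apply Proposition \ref{prop:disp} with $\beta=\alpha$, and with $B$ and $q\Lambda/\alpha^2$ large and fixed. Uniformly for $\ell$ in a given compact subset of $\re\ell>0$,
$$
\frac E{2q}\longrightarrow\hat\xi-\Psi(\ell),\qquad
\Psi(\ell)=-\frac i2\big((1+\ell)\log(1+\ell)-\ell\big)-\hat\e\,\ell .
$$
For large $t$ we have
$$
\im\Psi(it)=\Big(\frac\pi4-\hat\e\Big)t+O(\log t)>0,\qquad\im\Psi(t+it)=-\frac t2\log t+O(t)<0 .
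$$
On the segment between these two points, $\re\Psi=\frac t2\log t+O(t)>0$. So there is $\ell_0$ with $\re\ell_0>0$ and $\Psi(\ell_0)>0$. We take $\hat\xi=\Psi(\ell_0)$. By Hurwitz's theorem, $E$ has a zero $\ell\to\ell_0$. Since $\re\sqrt{1+\ell_0}>1$, Lemma \ref{lem:decay} shows that $W_{\lambda,\mu}$ decays exponentially. Finally $\re\lambda=\alpha^2\re\ell/q>0$. \qed

\end{document}
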